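\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,bbm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumptions}{The Assumptions}
\numberwithin{equation}{section}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{L}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\kb}{\overline{k}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Fixed-point proportions of rational maps]{Fixed-Point Proportions and Periodic Points of Rational Maps}
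\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fixed-point proportion of the iterated Galois group of an arbitrary separable rational map $f$ of degree at least $2$, and that of each of its arithmetic cosets. The answer is a finite sum of reciprocals of integers, which count curves on the square of a canonical cover of the projective line. We also show that these numbers give the asymptotic proportion of periodic points of $f$ over finite fields and modulo the primes of a number field. In characteristic zero, the fixed-point proportion vanishes for every map that is not exceptional in the sense of Makarov and Smirnov. It equals $1/2$ on a one-parameter family of cubic maps, almost all of which are neither Chebyshev nor Latt\`es maps. The main tool is a Ruelle operator on the Galois group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

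A rational map over a finite field is a self-map of a finite set, and one of its most basic statistics is the number of periodic points. A random self-map of a set of $q$ elements has roughly $\sqrt q$ of them. Rational maps need not behave in this way. The periodic points of a Chebyshev polynomial, for instance, can fill a definite proportion of the projective line. One would like to know when this happens and what the proportion is.

Galois theory offers an approach. A periodic point has rational preimages of all orders, so its Frobenius element fixes a vertex on every level of the tree of preimages. The measure of the set of such elements in the iterated Galois group is called the \emph{fixed-point proportion}.

The study of this quantity goes back to R.~W.~K.~Odoni \cite{Od85}, who showed that it vanishes for generic polynomials. R.~Jones \cite{Jo15} treated postcritically-finite polynomials outside an exceptional class (see also \cite{FJR26}). J.~Juul, P.~Kurlberg, K.~Madhu, and T.~Tucker \cite{JKMT16} applied fixed-point proportions to periodic points modulo primes, for maps with independent critical orbits and for quadratic polynomials. A.~Bridy, R.~Jones, G.~Kelsey, and R.~Lodge \cite{BJKL24} obtained results for classes of postcritically-finite rational maps and for most quadratic maps over finite fields. Much of this work rests on the fact that the numbers of fixed vertices form a martingale, which fails in general \cite{HZ24}. Recently J.~Fari\~na-Asategui and S.~Radi \cite{FR26} settled the case of all complex polynomials: the proportion is positive only for Chebyshev polynomials, up to sign and conjugacy.

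To our knowledge, the problem has remained open for general rational maps. Moreover, the connection with periodic points has given only upper bounds, apart from permutations and maps that come from algebraic groups. In this paper, we obtain a formula for the fixed-point proportion of every separable rational map, and we turn the upper bound into an asymptotic equality.

Our method is the thermodynamical formalism, in the form developed by Z.~Li for expanding Thurston maps \cite{Li14}. There the Ruelle operator $\RR$ sums a function over preimages, counted with local degrees. After normalization the iterates $\RR^n\one$ stay bounded and produce an eigenfunction. A convergence theorem for $\RR^n u$ then yields uniqueness and equidistribution. We carry this scheme over to the Galois group. Haar measure is the eigenmeasure, and the indicator function of the set that we want to measure is an eigenfunction.

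Two steps are different. First, the sequence $\RR^n\one$ may now be unbounded, and its boundedness is exactly what decides whether the proportion is positive. Second, the compactness that comes from distortion estimates in \cite{Li14} is replaced by the fact that the adjoint of $\RR$ cannot raise the dimension of a representation. This step is a variant of P.~Halmos's argument for automorphisms of compact groups \cite{Ha43}. The ergodic theory of sections of tree automorphisms is also used, in a different way, in \cite{FR26}.

\smallskip

We need some definitions to state the results.

Let $k$ be a perfect field with algebraic closure $\kb$, and let $f\in k(z)$ be separable of degree $d\geq2$. For a transcendental $t$, the sets $T_n=f^{-n}(t)$ are the levels of a rooted tree $T$. Put
\[
L=\kb(T),\qquad \GG=\Gal(L/k(t)),\qquad G=\Gal(L/\kb(t)).
\]
For $\sigma\in\Gal(\kb/k)$, let $G_\sigma$ be the coset of $G$ formed by the elements of $\GG$ that act on $\kb$ as $\sigma$. Let $\delta_n(\sigma)$ be the proportion of elements of $G_\sigma$ that fix a vertex of $T_n$. These numbers decrease to a limit $\delta(\sigma)$. The fixed-point proportion of the geometric iterated Galois group $G$ is $\delta(1)$.

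Among the finite Galois extensions of $\kb(t)$ in $L$ that coincide with their own pull-back by $f$, there is a largest one, $M$ (Proposition~\ref{propLargest}). Let $\pi\colon Y\to\PP^1$ be the corresponding cover of curves. Put $\Gamma=\Gal(M/\kb(t))$ and $\widetilde\Gamma=\Gal(M/k(t))$, and let $\Gamma_\sigma\subseteq\widetilde\Gamma$ be the image of $G_\sigma$. Some iterate of $f$ lifts to a map $F\colon Y\to Y$ that commutes with $\widetilde\Gamma$. For $c\in\widetilde\Gamma$, let $\kappa_{n,m}(c)$ be the number of irreducible components of the curve
\begin{equation}\label{eqCurve}
\{(x,y)\in Y\times Y \,|\, F^n(x)=F^m(y)\}
\end{equation}
that are mapped to themselves by the diagonal action of $c$. We will see that the limit
\[
\kappa(c)=\lim_{n\to+\infty}\,\lim_{m\to+\infty}\kappa_{n,m}(c)\in\N\cup\{+\infty\}
\]
exists.

Finally, suppose that $k$ is a finite field or a number field. We let $\FF$ range over the finite extensions of $k$ in the first case, and over the residue fields at the primes of good separable reduction in the second. We write $\Fr_\FF\in\Gal(\kb/k)$ for a corresponding Frobenius element, and $\Per(f,\FF)$ for the set of periodic points of $f$ in $\PP^1(\FF)$.

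\begin{theorem}[Main Theorem]\label{thmMain}
Let $k$ be a perfect field and $f\in k(z)$ be a separable rational map of degree at least $2$. Then for each $\sigma\in\Gal(\kb/k)$,
\begin{equation}\label{eqMain1}
\delta(\sigma)=\frac{1}{\card\Gamma}\sum_{c\in\Gamma_\sigma}\frac{1}{\kappa(c)},
\end{equation}
where $1/{+\infty}=0$. The number $\kappa(c)$ is finite if and only if the sequence $\{\kappa_{n,n}(c)\}_{n\in\N}$ is bounded. The function $\delta$ is continuous and takes rational values.

In addition, if $k$ is a finite field or a number field, then
\begin{equation}\label{eqMain2}
\frac{\card\Per(f,\FF)}{\card\PP^1(\FF)}-\delta(\Fr_\FF)\longrightarrow0\quad\text{as }\card\FF\longrightarrow+\infty.
\end{equation}
\end{theorem}

There is no hypothesis on the critical orbits, the monodromy, or the ramification. The theorem collects Corollary~\ref{corMeasure}, Proposition~\ref{propApprox}, and Theorem~\ref{thmPeriodic}.

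For example, for the Chebyshev polynomial $z^2-2$ over $\C$ we have $F(z)=z^2$ and $\Gamma=\{1,c\}$ with $c(z)=1/z$. For $m\geq n\geq1$ the components of \eqref{eqCurve} are the curves $x=\omega y^{2^{m-n}}$ with $\omega^{2^n}=1$, and $c$ preserves those with $\omega=\pm1$. So $\kappa(c)=2$ and $\kappa(1)=+\infty$, which gives the known value $\delta(1)=1/4$.

Following N.~Makarov and S.~Smirnov \cite{MS00}, we call $f$ \emph{exceptional} if $f^{-1}(\Sigma)\setminus\crit f=\Sigma$ for some non-empty finite set $\Sigma\subseteq\PP^1(\kb)$.

\begin{cor}\label{corZero}
Let $k$ and $f$ be as in the Main Theorem. Suppose that one of the following conditions holds:
\begin{enumerate}
\item[(i)] $M=\kb(t)$.
\item[(ii)] $k$ has characteristic $0$ and $f$ is not exceptional.
\item[(iii)] $f$ is a polynomial whose degree is not divisible by the characteristic of $k$, and $f$ is not conjugate over $\kb$ to plus or minus a Chebyshev polynomial.
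\end{enumerate}
Then $\delta(1)=0$. If $k$ is a finite field or a number field, then also
\[
\liminf_{\card\FF\to+\infty}\frac{\card\Per(f,\FF)}{\card\PP^1(\FF)}=0.
\]
\end{cor}

For $k=\C$, part (iii) is the theorem of \cite{FR26}. That theorem might suggest that a complex rational map with $\delta(1)>0$ has to be a Chebyshev or a Latt\`es map. This is false.

\begin{theorem}\label{thmExample}
For $\lambda\in\C\setminus\{0,-3,-1/3\}$, the geometric iterated Galois group of
\[
f_\lambda(z)=\lambda z\Bigl(\frac{z+3}{3z+1}\Bigr)^2
\]
has fixed-point proportion $1/2$.
\end{theorem}

The multipliers of $f_\lambda$ at $0$ and $\infty$ are $9\lambda$ and $9/\lambda$, whereas the multipliers of Chebyshev and Latt\`es maps are algebraic integers. So $f_4$, for instance, is of neither kind. The mechanism behind these examples is known for abstract groups and for arithmetic cosets (see the discussion in \cite{FJR26}).

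We point out that \eqref{eqMain1} is a formula and not a list. We do not enumerate the maps with $\delta(1)>0$, and we give no a priori bound for the level at which a bounded sequence $\kappa_{n,n}(c)$ stops growing. The special case $\kappa_{1,1}(c)=1$ is the classical condition for a cover to be bijective on rational points, which is studied in depth in \cite{GMS03,GTZ07}.

\smallskip

The paper is organized as follows. Section~\ref{sctNotation} fixes notation. In Section~\ref{sctCovers} we construct the cover $M$, and in Section~\ref{sctAssumptions} we record the standing hypotheses. In Section~\ref{sctExistence} we introduce the Ruelle operator and show that it has a locally constant eigenfunction when $\kappa(c)$ is finite. In Section~\ref{sctUniqueness} we prove the convergence theorem for its iterates and deduce \eqref{eqMain1}. In Section~\ref{sctPeriodic} we convert eigenfunctions into invariant measures on $\PP^1(\FF)$, which gives \eqref{eqMain2}. Corollary~\ref{corZero} and Theorem~\ref{thmExample} are proved in Section~\ref{sctExceptional}.

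\section{Notation}\label{sctNotation}

We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. The indicator function of a set $A$ is $\one_A$, and $\one$ is the constant function $1$. The local degree of $f$ at $x$ is $\deg_f(x)$, and $\crit f$ is the set of points where it exceeds $1$. All fields that contain $t$ lie in a fixed separable closure $\Omega$ of $\kb(t)$. In the tree $T$, the vertex $y\in T_{n+1}$ is joined to $f(y)\in T_n$.

Every coset of a closed subgroup of a profinite group carries its invariant probability measure, and integrals over cosets refer to this measure. Representations are continuous, unitary, and finite-dimensional.

We will use the orbit-counting formula for cosets. Let a profinite group act continuously on a finite set, let $H$ be a closed normal subgroup, and let $g$ be an element. Then \emph{the average number of fixed points of an element of $Hg$ is the number of $H$-orbits preserved by $g$}. Indeed, each point of such an orbit $O$ is fixed by the proportion $1/\card O$ of the coset, and the other points are never fixed.

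\section{Invariant covers}\label{sctCovers}

In this section we describe the self-similarity of $\GG$ and construct the cover that appears in the Main Theorem. In characteristic $0$, maps that lift to a Galois cover were studied by F.~Pakovich \cite{Pa20} under the name of generalized Latt\`es maps, and Proposition~\ref{propLargest} is close to his construction of a maximal orbifold.

Fix $y_1\in T_1$. As $f$ is separable, the substitution $t\mapsto y_1$ extends to a $\kb$-automorphism $\iota$ of $\Omega$. Put $y_n=\iota^n(t)\in T_n$. Then $\iota^n$ maps $T$ onto the subtree above $y_n$. In particular $\iota(L)\subseteq L$.

Let $\GG_n$ be the stabilizer of $y_n$ in $\GG$. For $g\in\GG_1$ we define
\[
\psi(g)=\iota^{-1}\circ g\circ\iota\in\GG.
\]
Up to the identification $\iota$, this is the restriction from $\Gal(L/k(y_1))$ to $\Gal(\iota(L)/k(y_1))$. So $\psi\colon\GG_1\to\GG$ is a continuous surjective homomorphism, and $\psi(g)$ acts on $\kb$ as $g$ does. The iterate $\psi^n$ is defined on $\GG_n$ and records the action on the subtree above $y_n$.

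\begin{definition}
A \emph{cover} is a finite Galois extension $M$ of $\kb(t)$ contained in $L$. Its \emph{pull-back} is the field $f^*M=\iota^{-1}(M(y_1))$. We call $M$ \emph{invariant} if $f^*M=M$. We call it \emph{periodic} if $(f^*)^sM=M$, that is, $\iota^s(M)=M(y_s)$, for some $s\in\N$.
\end{definition}

The field $f^*M$ is Galois over $\kb(t)$. Since $M$ is normal, it does not depend on the choice of $y_1$ and $\iota$. The operation $f^*$ commutes with taking composita.

\begin{lemma}\label{lmLift}
Let $M$ be an invariant cover, with curve $\pi\colon Y\to\PP^1$ and Galois group $\Gamma$.
\begin{enumerate}
\item[(i)] For each $n$ we have $[M(y_n):\kb(y_n)]=\card\Gamma$, and $\Gal(L/M)$ is transitive on $T_n$.
\item[(ii)] The embedding $F_1^*=\iota^{-1}|_M$ defines a separable map $F_1\colon Y\to Y$ of degree $d$ with $\pi\circ F_1=f\circ\pi$. The genus of $Y$ is at most $1$.
\item[(iii)] There is an automorphism $\phi$ of finite order of $\Aut(M/k(t))$, preserving $\Gamma$, such that $\phi(c)\circ F_1^*=F_1^*\circ c$. If $g\in\GG_1$ preserves $M$, then $\psi(g)|_M=\phi(g|_M)$.
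\end{enumerate}
\end{lemma}

\begin{proof}
Since $M(y_n)=\iota^n(M)$, we get $[M(y_n):\kb(y_n)]=\card\Gamma$. As $[\kb(y_n):\kb(t)]=d^n$, it follows that $[M(y_n):M]=d^n$. This gives (i).

The map $\iota^{-1}$ carries the extension $M(y_1)/M$ to $M/F_1^*(M)$ and sends $t=f(y_1)$ to $f(t)$. This gives the first claim in (ii). The bound on the genus follows from the Riemann--Hurwitz formula.

By (i), each $c\in\Aut(M/k(t))$ is the restriction of some $g\in\GG_1$. On $M$ we have $\psi(g)\circ F_1^*=F_1^*\circ c$. Since $M$ is generated by $F_1^*(M)$ and $t$, the element $\psi(g)$ preserves $M$, and its restriction $\phi(c)$ depends only on $c$. The homomorphism $\phi$ is injective because $F_1^*$ is. It does not change the action on $\kb$, so it permutes each coset of $\Gamma$. Hence its order divides $(\card\Gamma)!$.
\end{proof}

\begin{prop}\label{propLargest}
There is a largest invariant cover $M$. It is Galois over $k(t)$ and contains every periodic cover.
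\end{prop}

\begin{proof}
Invariant covers are closed under composita. So for the first claim it suffices to bound their degrees. Suppose that there is an invariant cover $M_0$ of degree greater than $8d^5$, and use the notation of Lemma~\ref{lmLift} for it.

\smallskip
\emph{Claim.} Every iterate $F_1^n\colon Y\to Y$ is a Galois covering.
\smallskip

If $Y$ has genus $1$, then $F_1^n$ is a separable isogeny followed by a translation, and the claim holds. So let $Y=\PP^1$. We regard $\Gamma$ as a group of M\"obius transformations. By Lemma~\ref{lmLift}(iii) it has an automorphism $\varphi$ with $F_1\circ\gamma=\varphi(\gamma)\circ F_1$.

The critical set of $F_1$ is non-empty, is $\Gamma$-invariant, and has fewer than $2d$ points. We place a critical point at $\infty$. Its stabilizer $B$ consists of affine maps and has index less than $2d$ in $\Gamma$. Thus $\card B>4d^4$, and $B'=B\cap\varphi^{-1}(B)$ has index less than $2d$ in $B$. Let $V$ be the group of translations in $B$.

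\emph{Case 1.} $\card V>2d^2$. Then $V'=V\cap B'$ has more than $d$ elements, and the characteristic $p$ is positive. Affine maps of order $p$ are translations, so $F_1(z+v)=F_1(z)+\varphi(v)$ for $v\in V'$. The set of finite poles of $F_1$ is $V'$-invariant and has at most $d$ points. It is therefore empty, and $F_1$ is a polynomial. The polynomial $F_1(z+v)-F_1(z)-F_1(v)+F_1(0)$ has degree at most $d$ in $v$ and vanishes for $v\in V'$, so it is zero. Hence each $F_1^n$ is a separable additive polynomial plus a constant, and is Galois.

\emph{Case 2.} $\card V\leq 2d^2$. Then $B/V$ is a group of roots of unity of order greater than $\card V$. It acts freely on $V\setminus\{0\}$, so $V$ is trivial. After a change of coordinate, $B$ consists of rotations $z\mapsto\zeta z$. The sets $F_1^{-1}(0)$ and $F_1^{-1}(\infty)$ are $B'$-invariant and have at most $d<\card B'$ points. So they lie in $\{0,\infty\}$. Hence $F_1(z)=az^{\pm d}$, and its iterates are Galois. The claim is proved.

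\smallskip
By the claim, $M_0(y_n)$ is Galois over $M_0$. By Lemma~\ref{lmLift}(i) it thus contains $T_n$. Any invariant cover $M'$ lies in $\kb(T_n)$ for some $n$, and then
\[
[M':\kb(t)]=[M'(y_n):\kb(y_n)]\leq[M_0(y_n):\kb(y_n)]=[M_0:\kb(t)].
\]
So the degrees are bounded, and $M$ exists. Since $f$ is defined over $k$, the group $\GG$ permutes the invariant covers. Hence it preserves $M$.

Finally, let $M'$ be a cover with $\iota^s(M')=M'(y_s)$. For $0\leq j\leq s$ we have $M'\subseteq\iota^s(L)\subseteq\iota^j(L)$. So $(f^*)^jM'=\iota^{-j}(M'(y_j))$ lies in $L$. The compositum of these fields is an invariant cover, and therefore $M'\subseteq M$.
\end{proof}

\section{The Assumptions}\label{sctAssumptions}

Replacing $f$ by an iterate changes neither $L$, nor $\delta$, nor the periodic points. By Proposition~\ref{propLargest} it does not change $M$ either. By Lemma~\ref{lmLift}(iii), after such a replacement $\phi$ is the identity. We therefore work in Sections~\ref{sctExistence}--\ref{sctPeriodic} under the following hypotheses.

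\begin{assumptions}\quad
\begin{enumerate}
\item $k$ is a perfect field and $f\in k(z)$ is separable of degree $d\geq2$.
\item $M$ is the largest invariant cover, $H=\Gal(L/M)$, and the lift $F=F_1$ of $f$ commutes with $\widetilde\Gamma=\Gal(M/k(t))$.
\item $c\in\widetilde\Gamma$, and $Z=\{g\in\GG\,|\,g|_M=c\}$ is the corresponding coset of $H$.
\end{enumerate}
\end{assumptions}

Under the Assumptions, $\psi(g)|_M=g|_M$ for all $g\in\GG_1$. Put $H_n=H\cap\GG_n$ and $Z_n=Z\cap\GG_n$. Since $H$ is transitive on $T_n$, the set $Z_n$ is a coset of $H_n$ and has measure $d^{-n}$ in $Z$. Since $\psi$ is surjective, it maps $H_{n+1}$ onto $H_n$ and $Z_{n+1}$ onto $Z_n$.

The intersection $Z_\infty=\bigcap_nZ_n$ is a coset of $\bigcap_nH_n$. We denote the invariant probability measures of $Z$, $Z_n$, and $Z_\infty$ by $\mu$, $\mu_n$, and $\mu_\infty$. Then $\psi$ maps $\mu_{n+1}$ to $\mu_n$, and $\mu_n\to\mu_\infty$ in the weak$^*$ topology. So $\psi$ preserves $\mu_\infty$.

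\section{Existence}\label{sctExistence}

We now define the Ruelle operator and relate its iterates to the curves \eqref{eqCurve}. The goal of the section is Theorem~\ref{thmExistence}, which produces an eigenfunction when $\kappa(c)$ is finite.

A \emph{class function} on $\GG$ or on $Z$ will mean a function that is invariant under conjugation by $H$. Suppose that $g\in\GG$ fixes $y\in T_n$. Choose $h\in H$ with $h(y_n)=y$, and call
\[
g_y=\psi^n(h^{-1}gh)
\]
the \emph{section} of $g$ at $y$. It is well defined up to conjugation by $H$, and it lies in the same coset of $H$ as $g$. Its fixed vertices correspond to those of $g$ above $y$.

The \emph{Ruelle operator} acts on class functions by
\[
\RR u(g)=\sum_{y\in T_1,\ g(y)=y}u(g_y).
\]
The value $\RR^nu(g)$ is given by the same sum over $T_n$. In particular, $X_n=\RR^n\one$ is the number of fixed vertices in $T_n$.

Let $A_n\subseteq\GG$ be the set where $X_n>0$. These sets are open and closed, and they decrease. Their intersection $A$ is the set of elements that fix an end of $T$. The function $\RR\one_{A_n}$ counts the vertices of $T_1$ that have a fixed descendant in $T_{n+1}$, so it is positive exactly on $A_{n+1}$.

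\begin{lemma}\label{lmDuality}
Let the Assumptions hold. For class functions $u\in L^2(\mu)$ and $w\in L^\infty(\mu)$, and for $n\in\N_0$,
\[
\int w\,\RR^nu\dd\mu=\int w\cdot(u\circ\psi^n)\dd\mu_n.
\]
In particular, $\int\RR u\dd\mu=\int u\dd\mu$.
\end{lemma}

\begin{proof}
The left-hand side is a sum of $d^n$ integrals, one for each $y\in T_n$. They are equal, because $H$ is transitive on $T_n$ and conjugation by $H$ preserves $\mu$. The integral for $y_n$ is $d^{-n}$ times the right-hand side. For the last claim take $w=\one$ and $n=1$.
\end{proof}

\begin{lemma}\label{lmCurves}
Under the Assumptions, $\kappa_{n,m}(c)=\int X_nX_m\dd\mu$. Consequently the limit
\[
\kappa_n=\lim_{m\to+\infty}\kappa_{n,m}(c)=\int X_n\dd\mu_\infty
\]
exists and is a positive integer.
\end{lemma}

\begin{proof}
The fiber of $F^n$ over the generic point of $Y$ consists of the embeddings $j\colon M\to\Omega$ such that $j\circ(F^*)^n$ is the identity of $M$. They correspond to the vertices of $T_n$, the embedding $j_y$ being determined by $j_y(t)=y$. So the irreducible components of \eqref{eqCurve} correspond to the orbits of $H$ on $T_n\times T_m$.

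For $g\in Z$ we have $g\circ j_y=j_{g(y)}\circ c$, since both sides agree on $t$ and on $(F^*)^n(M)$. Thus $c$ preserves a component if and only if $g$ preserves the corresponding orbit. The orbit-counting formula gives the first claim.

By Lemma~\ref{lmDuality}, $\int X_nX_m\dd\mu=\int X_n\dd\mu_m$. These integers converge to $\int X_n\dd\mu_\infty$, and $X_n\geq1$ on $Z_\infty$.
\end{proof}

\begin{theorem}\label{thmExistence}
Under the Assumptions, the sequence $\{\kappa_n\}$ is non-decreasing, so its limit $\kappa(c)$ exists. If $\kappa(c)<+\infty$, then there is $m\in\N$ such that
\[
A\cap Z=A_m\cap Z\qquad\text{and}\qquad\RR\one_A=\one_A\ \text{ everywhere on }Z,
\]
and the functions $X_n$ are uniformly bounded on $Z$.
\end{theorem}

\begin{proof}
In this proof all sets and functions are restricted to $Z$. For $g\in Z_\infty$,
\begin{equation}\label{eqSplit}
X_{n+1}(g)=X_n(\psi(g))+\sum_{y\in T_1\setminus\{y_1\},\ g(y)=y}X_n(g_y).
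\end{equation}
Integrating against the $\psi$-invariant measure $\mu_\infty$ gives $\kappa_{n+1}\geq\kappa_n$.

Suppose that $\kappa(c)<+\infty$. Then $\kappa_{n+1}=\kappa_n$ for some $n$. The sum in \eqref{eqSplit} is locally constant and non-negative, and it has integral $0$. So it vanishes on $Z_\infty$, which means that $\RR\one_{A_n}=1$ on $Z_\infty$.

The compact group $H$ is transitive on the ends of $T$. Hence every element of $A$ is conjugate under $H$ to an element of $Z_\infty$, and $\RR\one_{A_n}=1$ on $A$. By compactness, the open set where $\RR\one_{A_n}=1$ contains $A_m$ for some $m\geq n$.

Let $j\geq m$. On $A_{j+1}$ we have $1\leq\RR\one_{A_j}\leq\RR\one_{A_n}=1$. Therefore
\[
\RR\one_{A_j}=\one_{A_{j+1}}.
\]
By Lemma~\ref{lmDuality} we get $\mu(A_{j+1})=\mu(A_j)$. The set $A_j\setminus A_{j+1}$ is open, so it is empty. Hence $A=A_m$ and $\RR\one_A=\one_A$.

Finally, $X_m\leq d^m\one_A$. Applying $\RR$ repeatedly gives $X_j\leq d^m\one_A$ for all $j\geq m$.
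\end{proof}

\section{Uniqueness}\label{sctUniqueness}

In this section we show that the iterates of $\RR$ forget everything about a function except its integral (Theorem~\ref{thmConvergence}). It follows that $\RR$ fixes at most one line of class functions in $L^2(\mu)$, and this determines $\mu(A\cap Z)$. The maximality of $M$ enters through the next lemma.

Let $\rho$ be a representation of $H$, and let $K_n$ be the kernel of $\psi^n\colon H_n\to H$. The space of vectors fixed by $K_n$ is invariant under $H_n$. On this space we define a representation $\rho_n$ of $H$ by
\[
\rho_n(\psi^n(h))=\rho(h),\qquad h\in H_n.
\]
This operation commutes with direct sums and does not increase dimension. Since $K_{n+1}=\{h\in H_n\,|\,\psi^n(h)\in K_1\}$, we have $\rho_{n+1}=(\rho_n)_1$.

\begin{lemma}\label{lmNoPeriodic}
Let the Assumptions hold. If $\tau$ is an irreducible representation of $H$ and $\tau_s\cong\tau$ for some $s\in\N$, then $\tau$ is trivial.
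\end{lemma}

\begin{proof}
As $\tau_s$ and $\tau$ have the same dimension, the representations $\tau|_{H_s}$ and $\tau\circ\psi^s$ of $H_s$ are isomorphic. Let $M'$ be the fixed field of $\ker\tau$, a finite extension of $M$. The kernels of these two representations have the fixed fields $M'(y_s)$ and $\iota^s(M')$, respectively. Hence $\iota^s(M')=M'(y_s)$.

Let $M''\subseteq L$ be the Galois closure of $M'$ over $\kb(t)$. Then $\iota^s(M'')$ is the Galois closure of $M'(y_s)$ over $\kb(y_s)$, so it lies in $M''(y_s)$. On the other hand,
\[
[M''(y_s):\kb(y_s)]\leq[M'':\kb(t)]=[\iota^s(M''):\kb(y_s)].
\]
Thus $\iota^s(M'')=M''(y_s)$, and $M''$ is a periodic cover. By Proposition~\ref{propLargest} we get $M'=M$.
\end{proof}

\begin{lemma}\label{lmEscape}
Let the Assumptions hold, and let $\rho$ be a representation of $H$. Then each non-trivial irreducible representation of $H$ occurs in $\rho_n$ for only finitely many $n$.
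\end{lemma}

\begin{proof}
The dimension of $\rho_n$ is eventually constant. From then on, $\dim\tau_1=\dim\tau$ for each irreducible constituent $\tau$ of $\rho_n$. So the number of constituents, counted with multiplicity, is non-decreasing. It is bounded, and hence constant for $n\geq n_0$, say.

It follows that for each constituent $\tau$ of $\rho_{n_0}$, all the representations $\tau,\tau_1,\tau_2,\dots$ are irreducible. These finitely many sequences contain the constituents of $\rho_n$ for all $n\geq n_0$. By Lemma~\ref{lmNoPeriodic}, a non-trivial representation appears at most once in each sequence.
\end{proof}

\begin{theorem}\label{thmConvergence}
Let the Assumptions hold. For each class function $u\in L^2(\mu)$ and each locally constant class function $w$ on $Z$,
\[
\lim_{n\to+\infty}\int w\,\RR^nu\dd\mu=\int u\dd\mu\int w\dd\mu_\infty.
\]
\end{theorem}

\begin{proof}
For constant $u$ this follows from Lemma~\ref{lmDuality}. So we may assume that $\int u\dd\mu=0$.

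Fix $z\in Z_\infty$, and define functions on $H$ by $U(h)=u(hz)$ and $W(h)=w(hz)$. We have $Z_n=H_nz$, and $\psi^n(z)=b_nz$ for some $b_n\in H$. By Lemma~\ref{lmDuality},
\[
\int w\,\RR^nu\dd\mu=\int_{H_n}W(h)\,U(\psi^n(h)b_n)\dd h.
\]

The function $W$ factors through a finite quotient of $H$. So it is a matrix coefficient $W(h)=\langle\rho(h)v,v'\rangle$ of some representation $\rho$. Let $P_n$ be the orthogonal projection onto the vectors fixed by $K_n$, and put
\[
W_n(h)=\langle\rho_n(h)P_nv,P_nv'\rangle,\qquad h\in H.
\]
For $h\in H_n$, the average of $W$ over $hK_n$ is $W_n(\psi^n(h))$. Therefore $\|W_n\|_\infty\leq\|W\|_\infty$ and
\[
\int w\,\RR^nu\dd\mu=\int_HW_n(h)\,U(hb_n)\dd h.
\]

Let $U=\sum_\tau U_\tau$ be the Peter--Weyl decomposition, where $\overline{U_\tau}$ is a sum of matrix coefficients of the irreducible representation $\tau$. This decomposition commutes with right translations. Hence
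\[
\Bigl|\int w\,\RR^nu\dd\mu\Bigr|^2\leq\|W\|_\infty^2\sum_{\tau\text{ occurs in }\rho_n}\|U_\tau\|_2^2.
\]
The series $\sum_\tau\|U_\tau\|_2^2$ converges, and the term of the trivial representation is zero. By Lemma~\ref{lmEscape}, the right-hand side tends to $0$.
\end{proof}

We can now prove the first part of the Main Theorem.

\begin{cor}\label{corMeasure}
Under the Assumptions, $\mu(A\cap Z)=1/\kappa(c)$, and $\kappa(c)$ is finite if and only if $\{\kappa_{n,n}(c)\}$ is bounded. Consequently, \eqref{eqMain1} holds.
\end{cor}

\begin{proof}
An element fixes an end if and only if it fixes a vertex of $T_1$ at which its section fixes an end. So $\one_A\leq\RR\one_A$. Both sides have the same integral by Lemma~\ref{lmDuality}. Hence $\RR\one_A=\one_A$ almost everywhere on $Z$. Since $\RR$ respects null sets, the same holds for every power of $\RR$.

We apply Theorem~\ref{thmConvergence} with $u=\one_A$ and $w=X_n$, and obtain
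\begin{equation}\label{eqKey}
\mu(A\cap Z)\,\kappa_n=\int_{A\cap Z}X_n\dd\mu\leq\int X_n\dd\mu=1.
\end{equation}
If $\kappa(c)=+\infty$, this gives $\mu(A\cap Z)=0$. If $\kappa(c)<+\infty$, then $X_n$ vanishes on $Z\setminus A$ for large $n$ by Theorem~\ref{thmExistence}. So equality holds in \eqref{eqKey} for such $n$. This proves the first claim.

If $\kappa(c)$ is finite, then $\kappa_{n,n}(c)=\int X_n^2\dd\mu$ is bounded by Theorem~\ref{thmExistence}. Conversely, the Cauchy--Schwarz inequality gives $1\leq\mu(A_n\cap Z)\,\kappa_{n,n}(c)$. So if $\kappa_{n,n}(c)$ is bounded, then $\mu(A\cap Z)>0$.

Finally, $G_\sigma$ is the union of the $\card\Gamma$ cosets of $H$ that correspond to the elements of $\Gamma_\sigma$, and these cosets have equal measure.
\end{proof}

To count periodic points we need eigenfunctions that are defined on all cosets at once.

\begin{prop}\label{propApprox}
Let $k$ and $f$ satisfy the Assumptions. There are locally constant functions $u_m\colon\GG\to\{0,1\}$, invariant under conjugation by $\GG$, such that $\RR u_m=u_m$ and
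\[
\delta_m^-(\sigma)=\int_{G_\sigma}u_m\leq\delta(\sigma)\leq\delta_m(\sigma).
\]
Both $\delta_m^-$ and $\delta_m$ converge to $\delta$ uniformly on $\Gal(\kb/k)$, and $\delta$ is continuous.
\end{prop}

\begin{proof}
The subset of $\GG$ on which $\RR\one_{A_m}\neq\one_{A_m}$ is open, closed, and invariant under conjugation. The same is true of its image in $\widetilde\Gamma$, and hence of the complement $C_m$ of this image. Define
\[
u_m(g)=\one_{A_m}(g)\,\one_{C_m}(g|_M).
\]
Sections do not change $g|_M$, so $\RR u_m=u_m$.

If $c\in C_m$, then $A_{m+1}$ and $A_m$ agree on the coset $Z$ of $c$. Thus $c\in C_{m+1}$, and by induction $A_m$ and $A$ agree on $Z$. So the functions $u_m$ increase and are bounded by $\one_A$. By Theorem~\ref{thmExistence}, every $c$ with $\kappa(c)<+\infty$ lies in some $C_m$. By Corollary~\ref{corMeasure}, $A$ is a null set in the remaining cosets. Hence $\delta_m^-$ increases to $\delta$ pointwise.

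The functions $\delta_m^-$ and $\delta_m$ are locally constant. So $\delta$ is both lower and upper semi-continuous, and the convergence is uniform by Dini's theorem.
\end{proof}

\section{Periodic points}\label{sctPeriodic}

In this section $k$ is a finite field or a number field. A map of a finite set can lose almost all of its periodic points when a single value is changed. For a lower bound we therefore need an exact identity, valid also at the ramified points. We obtain it by averaging over inertia groups, as in the theory of Artin $L$-functions \cite{Se65}.

Fix $\FF$, and put $q=\card\FF$. Let $R$ be $k$ if $k$ is finite, and the local ring of $k$ at the prime with residue field $\FF$ otherwise. Then $f$ is a finite endomorphism of the normal scheme $\PP^1_R$, whose function field is $k(t)$.

Let $x\in\PP^1(\FF)$. Let $w$ be an $\overline\FF$-valued point above $x$ of the normalization of $\PP^1_R$ in $L$, regarded as a ring homomorphism. The group $\GG$ acts transitively on such points \cite[Chapter~V, \S2]{Bo89}. Put
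\[
I_w=\{g\in\GG\,|\,w\circ g=w\},\qquad\Phi_w=\{g\in\GG\,|\,w\circ g=w^q\}.
\]
Then $\Phi_w$ is a coset of $I_w$, and its conjugacy class depends only on $x$. For a locally constant function $u$ on $\GG$ that is invariant under conjugation by $\GG$, we define
\[
\widehat u(x)=\int_{\Phi_w}u.
\]

The next lemma says that $\RR$ becomes the sum over rational preimages.

\begin{lemma}\label{lmFrobenius}
For such $u$ and each $x\in\PP^1(\FF)$,
\[
\widehat{\RR u}(x)=\sum_{x'\in f^{-1}(x)\cap\PP^1(\FF)}\widehat u(x').
\]
\end{lemma}

\begin{proof}
The normalization of $\PP^1_R$ in $k(y)$, for $y\in T_1$, is again $\PP^1_R$, mapping by $f$. So $y\mapsto w(y)$ maps $T_1$ onto $f^{-1}(x)\subseteq\PP^1(\overline\FF)$. By the transitivity statement above, applied to $L/k(y)$, the fibers of this map are the orbits of $I_w$.

For $g\in\Phi_w$ we have $w(g(y))=w(y)^q$. So if $x'=w(y)$ is not $\FF$-rational, then no element of $\Phi_w$ fixes $y$.

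If $x'$ is $\FF$-rational, then $\Phi_w$ preserves the orbit $O=I_wy$. The elements of $\Phi_w$ that fix $y$ have relative measure $1/\card O$, and they form the Frobenius coset of $w$ for the extension $L/k(y)$. Taking the section at $y$ amounts to restricting to a Galois subextension of $L/k(y)$ that is identified with $L/k(t)$. This maps that coset onto a Frobenius coset at $x'$ and preserves the invariant measures. Thus $y$ contributes $\widehat u(x')/\card O$ to $\int_{\Phi_w}\RR u$. Summing over $y\in O$ and over the orbits gives the claim.
\end{proof}

We also use the Chebotarev density theorem for function fields. For $u$ as above, it states that
\begin{equation}\label{eqChebotarev}
\sum_{x\in\PP^1(\FF)}\widehat u(x)=q\int_{G_{\Fr_\FF}}u+O(\sqrt q),
\end{equation}
with a constant that does not depend on $\FF$. See \cite[Section~6.4]{FJ08} for finite $k$. For number fields one combines this with the fact that, modulo almost all primes, a finite Galois cover keeps its geometric Galois group and has bounded genus, as in \cite{JKMT16}.

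\begin{theorem}\label{thmPeriodic}
Let $k$ and $f$ satisfy the Assumptions, with $k$ a finite field or a number field. Then \eqref{eqMain2} holds.
\end{theorem}

\begin{proof}
Fix $m\in\N$, and let $u_m$ be as in Proposition~\ref{propApprox}. By Lemma~\ref{lmFrobenius}, the weights $\widehat u_m(x)\in[0,1]$ define an $f$-invariant measure on the finite set $\PP^1(\FF)$. Such a measure is supported on the periodic points. So by \eqref{eqChebotarev},
\[
\card\Per(f,\FF)\geq\sum_{x\in\PP^1(\FF)}\widehat u_m(x)=q\,\delta_m^-(\Fr_\FF)+O(\sqrt q).
\]

The upper bound is the one used in \cite{JKMT16}. A periodic point $x$ has an $\FF$-rational preimage under $f^m$. Unless $x$ is one of the at most $2d^m$ critical values of $f^m$ over $\overline\FF$, the map $y\mapsto w(y)$ is injective on $T_m$, and so $\Phi_w\subseteq A_m$. Applying \eqref{eqChebotarev} to $\one_{A_m}$, we get
\[
\card\Per(f,\FF)\leq q\,\delta_m(\Fr_\FF)+O(\sqrt q).
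\]

The constants depend on $m$ but not on $\FF$. We let $q\to+\infty$ and then $m\to+\infty$, using the uniform convergence in Proposition~\ref{propApprox}.
\end{proof}

\section{Exceptional maps}\label{sctExceptional}

We now deduce Corollary~\ref{corZero} and Theorem~\ref{thmExample}. Here $f$ is again the original map, $F_1$ is its lift to $Y$, and $F=F_1^r$ is an iterate that commutes with $\widetilde\Gamma$. The elements of $\Gamma$ are regarded as automorphisms of $Y$.

\begin{lemma}\label{lmObstructions}
Let $c\in\Gamma$ satisfy $\kappa(c)<+\infty$.
\begin{enumerate}
\item[(i)] $c\neq1$, and $c$ has a fixed point in $Y$.
\item[(ii)] If $c(a)=a$ and $F^s(a)=a$ for some $s\in\N$, then $e=\deg_{F^s}(a)$ is equal to $1$ or is divisible by the characteristic of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each excluded case we show that $\kappa_{n,n}(c)$ is unbounded, which contradicts Corollary~\ref{corMeasure}.

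(i) The curves $\{F^n(x)=F^n(y)\}$ increase strictly with $n$. So $\kappa_{n,n}(1)\geq n+1$. If $c$ has no fixed point, then $Y$ has genus $1$ and $c$ is a translation. The components of these curves are then graphs of translations, and $c$ preserves all of them.

(ii) Suppose that $e\geq2$ is not divisible by the characteristic. There is a formal B\"ottcher coordinate $\zeta$ at $a$ with $\zeta\circ F^s=\zeta^e$, and it is unique up to a constant factor. As $c$ commutes with $F$, the series $\zeta\circ c$ is a constant multiple of $\zeta$.

For a root of unity $\omega$ of order $e^j$, the formal branch $\zeta(y)=\omega\zeta(x)$ at $(a,a)$ is therefore preserved by $c$. It lies on the curve $\{F^{sj}(x)=F^{sj}(y)\}$, and the component that contains it is preserved by $c$. For $j\geq1$ it does not lie on the corresponding curve for $j-1$. Hence $\kappa_{sj,sj}(c)\geq j+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corZero}]
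Suppose that $\delta(1)>0$. By \eqref{eqMain1} there is $c\in\Gamma$ with $\kappa(c)<+\infty$. We show that each of the three conditions fails. For (i) this is clear, since $c\neq1$.

For (ii), let the characteristic be $0$. The map $F$ sends the non-empty finite set of fixed points of $c$ into itself. So $c(a)=a=F^s(a)$ for some $a\in Y$ and $s\in\N$, and $\deg_{F^s}(a)=1$ by Lemma~\ref{lmObstructions}. Put $p=\pi(a)$ and $l=rs$. From $\pi\circ F^s=f^l\circ\pi$ we get $f^l(p)=p$ and $\deg_{f^l}(p)=1$. Define
\[
S_n=\{x\in f^{-n}(p)\,|\,\deg_{f^n}(x)=1\}.
\]
Then $p\in S_l$, and the sets $S_{jl}$ increase with $j$.

The inertia group in $G$ of a place of $L$ above $a$ maps onto the stabilizer of $a$ in $\Gamma$. So it contains an element $g$ with $g|_M=c$. This inertia group fixes a vertex of $T_n$ for each point of $S_n$. By Theorem~\ref{thmExistence}, the number of vertices of $T_{jl}$ fixed by $g$ is bounded. Hence $\bigcup_jS_{jl}$ is finite. Since $S_{jl+i}\subseteq f^{-i}(S_{jl})$, the set $\Sigma=\bigcup_{n\geq0}S_n$ is finite as well. Moreover,
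\[
f^{-1}(\Sigma)\setminus\crit f=\bigcup_{n\geq1}S_n=\Sigma.
\]
So $f$ is exceptional.

For (iii), let $f$ be a polynomial whose degree is not divisible by the characteristic. The set $E=\pi^{-1}(\infty)$ satisfies $F_1^{-1}(E)=E$. So $F_1$ permutes $E$ and is totally ramified at its points. By the Riemann--Hurwitz formula, $Y=\PP^1$ and $\card E\leq2$. By Lemma~\ref{lmObstructions}(ii), $c$ fixes no point of $E$.

We can thus choose a coordinate in which $E=\{0,\infty\}$, $c(z)=1/z$, and $F_1(z)=bz^{\pm d}$. The group $\Gamma$ preserves $E$, so it is dihedral of some order $2m$. Up to an affine change of the variable $t$, we have $\pi(z)=z^m+z^{-m}$. Since $F_1\circ c=\gamma\circ F_1$ for some $\gamma\in\Gamma$, we get $b^{2m}=1$. Therefore $f(z+z^{-1})=\pm(z^d+z^{-d})$, and $f$ is plus or minus a Chebyshev polynomial.

Finally, let $k$ be a finite field or a number field. Every open subgroup of $\Gal(\kb/k)$ contains $\Fr_\FF$ for fields $\FF$ of arbitrarily large cardinality. So the last claim follows from \eqref{eqMain2} and the continuity of $\delta$.
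\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmExample}]
Write $\lambda=a^2$, and consider the odd map
\[
Q(z)=a\,\frac{z^3+3z}{3z^2+1}.
\]
It satisfies
\begin{equation}\label{eqRedei}
Q(z)^2=f_\lambda(z^2)\qquad\text{and}\qquad\frac{a+Q(z)}{a-Q(z)}=\Bigl(\frac{1+z}{1-z}\Bigr)^3.
\end{equation}
So $z\mapsto z^2$ maps the tree of preimages of $\sqrt t$ under $Q$ isomorphically onto $T$. We compute the proportion in the group $\Gal(\Omega/\C(t))$, whose Haar measure projects to that of $G$. This group splits into two halves according to the action on $\sqrt t$.

First suppose that $g(\sqrt t)=-\sqrt t$. Let $z$ be a vertex of the tree of $Q$ with $g(z)=-z$, and put $v=(a+z)/(a-z)$. Then $g(v)=1/v$. By \eqref{eqRedei}, the solutions of $Q(z')=z$ correspond to the cube roots $\xi=(1+z')/(1-z')$ of $v$. The map $\xi\mapsto1/g(\xi)$ permutes these three roots and reverses their cyclic order. So it fixes one of them, and the corresponding $z'$ satisfies $g(z')=-z'$. By induction $g$ fixes an end of $T$. This half therefore contributes $1/2$.

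The other half acts on $T$ as the geometric iterated Galois group of $Q$. By Corollary~\ref{corZero}(ii), it remains to check that $Q$ is not exceptional.

The critical values of $Q$ are $\pm a$, and neither has a non-critical preimage. If $Q^{-1}(\Sigma)\setminus\crit Q=\Sigma$ for a non-empty finite set $\Sigma$, then
\[
\card\Sigma=3\card(\Sigma\setminus\{a,-a\}).
\]
This forces $\Sigma=\{a,-a,b\}=Q^{-1}(b)$ for some point $b$. As $Q$ is odd, $b=Q(a)=Q(-a)$ is $0$ or $\infty$. Hence $a^2=-3$ or $a^2=-1/3$, and these values of $\lambda$ were excluded.
\end{proof}

\end{document}
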